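# Optimal rates for the equilibrium fluctuations of a nongradient energy conserving model

Claude

*Autonomous unpublished manuscript*

**Abstract.** Hernández proved that the equilibrium energy fluctuations of a one-dimensional nongradient energy conserving diffusion converge to an Ornstein–Uhlenbeck process. Under weaker hypotheses, we prove convergence in every dimension, in the optimal range of Sobolev spaces, and with an explicit rate. The rate for the transition laws is $N^{-1/2}$ for $d=1$, $N^{-1+\varepsilon}$ for $d=2$, and $N^{-1}$ for $d\ge3$. We prove matching lower bounds, up to the $\varepsilon$ in $d=2$. The main step is a decay estimate for the minimizer of Varadhan's variational formula, with an exponent independent of the ellipticity ratio.

## 1. Introduction

### The model

Let $d\ge1$. A bond of $\mathbb Z^d$ or of $\mathbb T_N^d=(\mathbb Z/N\mathbb Z)^d$ is a pair $b=(x,y)$ with $y=x+e_i$. Whenever a bond $b$ appears, $x$ and $y$ denote its endpoints. Put
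$$X_b=p_x\partial_{p_y}-p_y\partial_{p_x},\qquad a_b=\tau_xa_i,$$
where $\tau_x$ is the shift. Our only assumption is:

> $a_1,\dots,a_d$ are Lipschitz functions of finitely many coordinates, and $0<a_-\le a_i\le a_+<\infty$.

Let $\nu$ be the standard Gaussian product measure, with expectation $E$. Let $p(t)$ be the diffusion on $\mathbb R^{\mathbb T_N^d}$ with generator $\frac{N^2}2\sum_bX_ba_bX_b$, started from $\nu$. Its Dirichlet form is
$$\mathcal E(f,g)=\frac{N^2}2\sum_bE[a_b\,X_bf\,X_bg].$$
Other temperatures reduce to this case by rescaling $p$. The energy fluctuation field is
$$Y_t^N(\phi)=N^{-d/2}\sum_z\phi(z/N)\,(p_z(t)^2-1).$$
The diffusion matrix $\bar a$ is the symmetric matrix given by
$$\theta\cdot\bar a\theta=\inf_FQ_\theta(F),\qquad Q_\theta(F)=\sum_{i=1}^dE\Big[a_i\Big(\theta_ip_0p_{e_i}+\sum_{z\in\mathbb Z^d}X_{(0,e_i)}\tau_zF\Big)^2\Big].\tag{1.1}$$
The infimum is over polynomials or, equivalently by density, over local Schwartz functions.

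Set $A=\nabla\cdot\bar a\nabla$ and $S_t=e^{tA}$ on $\mathbb T^d$. Let $\mathcal Y$ be the stationary Ornstein–Uhlenbeck process, that is, the centered Gaussian process with
$$\mathbb E[\mathcal Y_t(\phi)\mathcal Y_{t'}(\psi)]=2\int\phi\,S_{|t-t'|}\psi .$$

### Previous results

Hernández [1] treated $d=1$ with a rate $a(p_0,p_1)$ having bounded continuous derivatives. Using Varadhan's method [2], he proved that $Y^N\to\mathcal Y$ in law in $C([0,T],H^{-\sigma})$ for $\sigma>3/2$, without a rate. Olla–Sasada [3] and Liverani–Olla–Sasada [4] obtained qualitative results for related one-dimensional energy models.

A quantitative theory has since been developed for other nongradient systems, starting with Giunti–Gu–Mourrat [5].

- Gu–Mourrat–Nitzschner [6] obtained a polynomial rate for the two-point function of particles in continuous space.
- For speed-change exclusion, Funaki–Gu–Wang [7] showed that restricting the analogue of (1.1) to a box of size $\ell$ costs $O(\ell^{-c})$ for some $c>0$. This was applied to relaxation and to quadratic fluctuations in [8, 9].

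The exponents in these homogenization estimates are unspecified positive numbers depending on the ellipticity ratio. The rate $N^{-\min(d/2,1)}$ is known for symmetric simple exclusion, which is a gradient model (Gess–Konarovskyi [10]). To my knowledge, no optimal rate was known for a nongradient model, and no rate at all for the present one.

### Results

Let
$$\beta=\tfrac12\ \ (d=1),\qquad \beta\in(0,1)\text{ arbitrary}\ \ (d=2),\qquad \beta=1\ \ (d\ge3).$$

**Theorem 1.** Fix $T>0$. There is a constant $C$, depending only on $T,\beta,d$ and the rates, such that the following hold.

**(a)** For $t\le T$ and real $\phi\in C^3(\mathbb T^d)$,
$$\Big\|\mathbb E\big[e^{\mathrm iY_t^N(\phi)}\,\big|\,p(0)\big]-e^{\mathrm iY_0^N(S_t\phi)+\|S_t\phi\|_{L^2}^2-\|\phi\|_{L^2}^2}\Big\|_{L^2(\nu)}\le C(1+\|\phi\|_{C^3})^3N^{-\beta}.\tag{1.2}$$

**(b)** For $t_1,\dots,t_m\in[0,T]$ and real $\phi_1,\dots,\phi_m\in C^3(\mathbb T^d)$,
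$$\Big|\mathbb Ee^{\mathrm i\sum_jY^N_{t_j}(\phi_j)}-\mathbb Ee^{\mathrm i\sum_j\mathcal Y_{t_j}(\phi_j)}\Big|\le Cm\Big(1+\sum_j\|\phi_j\|_{C^3}\Big)^3N^{-\beta}.\tag{1.3}$$

**(c)** $Y^N\to\mathcal Y$ in law in $C([0,T],H^{-\sigma}(\mathbb T^d))$ for every $\sigma>d/2$.

**(d)** For every $d$ and all rates, there is a smooth $\phi$ for which the left sides of (1.2), at any fixed $t>0$, and of (1.3), with $m=1$, are at least $cN^{-d/2}$ for large $N$.

Suppose moreover that $d\ge3$ and that the model is nongradient, in the sense that $F=0$ is not a minimizer of (1.1) for some $\theta$. Then, for some smooth $\phi$, the supremum over $t\le T$ of the left side of (1.2) is at least $c/N$ for large $N$.

Thus both rates are exactly optimal in the setting of [1]. The rate in (1.2) is also exactly optimal for nongradient models in $d\ge3$. A factor $N^\varepsilon$ remains open in $d=2$, and we do not claim that (1.3) is optimal for $d\ge3$. The range in (c) is optimal because white noise does not belong to $H^{-d/2}$.

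**Theorem 2.** For every $\varepsilon>0$ there is $C$ such that, for all $\ell\ge1$ and $|\theta|\le1$, some polynomial $F$ in the variables $(p_z)_{z\in[-\ell,\ell]^d}$ satisfies
$$Q_\theta(F)-\theta\cdot\bar a\theta\le C\ell^{-(d+2)+\varepsilon}.$$

### Method

We expand the minimizer of (1.1) in Hermite polynomials. High degrees are controlled by a Hardy inequality with an arbitrarily small constant. In each low degree, the coefficients converge at large scales to a harmonic function of the relative positions of finitely many particles. Its monopole vanishes by the equation, and its dipole vanishes by permutation symmetry. This gives the exponent $d+2$.

The compactness argument follows the idea of Avellaneda–Lin [11]. Hermite expansions were used to study closed forms by Savu [12], and weights in the degree by Landim–Olla–Varadhan [13]. The particle coordinates in (2.6) come from the duality for constant rates of Giardinà–Kurchan–Redig [14].

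## 2. Hermite coordinates

### 2.1 Series and forms

A *configuration* is a finitely supported map $k:\mathbb Z^d\to\mathbb N_0$. We view it as a collection of $|k|=\sum_zk_z$ particles, and call $|k|$ its degree. Write $\delta_z$ for one particle at $z$, and $k_b=k_x+k_y$. The orthonormal Hermite products $h_k$ satisfy
$$X_bh_k=\sqrt{k_y(k_x+1)}\,h_{k+\delta_x-\delta_y}-\sqrt{k_x(k_y+1)}\,h_{k-\delta_x+\delta_y}.\tag{2.1}$$
A *$b$-block* is the finite set of configurations with prescribed $k_b$ and prescribed values off $b$. The matrix $X_b$ is antisymmetric and block diagonal. It generates rotations and $e^{\pi X_b}=(-1)^{k_b}$. Hence its eigenvalues on a block are $\mathrm i$ times integers of the parity of $k_b$.

A *series* is a family $u=(u(k))_{k\ne0}$, thought of as $\sum u(k)h_k$, with no summability assumed. A *form* is a family $\omega=(\omega_b(k))_{b,k}$, where $k=0$ is allowed. Put
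$$Xu=(X_bu)_b,\qquad X^*\omega=-\sum_bX_b\omega_b .$$
Every coefficient of these is a finite sum.

Series and forms invariant under translations by $N\mathbb Z^d$ are called *$N$-periodic*. Their norm $\|\cdot\|_N$ is the $\ell^2$ norm over translation orbits. They are *finite* if they are supported on finitely many orbits. The operators $X$ and $X^*$ are adjoint when one argument is finite.

For $N=1$ we say *stationary* and write $\|\cdot\|$. Thus a stationary form has $\|\omega\|^2=\sum_iE[\omega_{(0,e_i)}^2]$. For stationary forms of finite norm, define
$$(\mathbf a\omega)_b=a_b\omega_b,\qquad \operatorname{sl}(\omega)=\big(\omega_{(0,e_i)}(\delta_0+\delta_{e_i})\big)_{i\le d}.$$
Let $\pi_\theta$ be the form equal to $\theta_ip_xp_y$ on bonds of direction $i$. Let $\mathcal X$ be the closure of $\{Xu:u\text{ finite and stationary}\}$. By (2.1), $\operatorname{sl}$ vanishes on $\mathcal X$, and so $X^*\pi_\theta=0$.

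By Lax–Milgram, there is a unique $\xi_\theta\in\pi_\theta+\mathcal X$ with $X^*\mathbf a\xi_\theta=0$. It satisfies
$$\theta\cdot\bar a\theta=\langle\xi_\theta,\mathbf a\xi_\theta\rangle\ge a_-|\theta|^2,\qquad \operatorname{sl}(\mathbf a\xi_\theta)=\bar a\theta.\tag{2.2}$$

### 2.2 The radius

Lattice distances are taken in the supremum norm. If $k\ne0$ has particles at $x_1,\dots,x_{|k|}$, define
$$\bar x(k)=\frac1{|k|}\sum_jx_j,\qquad \rho(k)=1+\log\sum_{j,l}e^{|x_j-x_l|}.$$
Then
$$\max(\operatorname{diam}k,\,2\log|k|)\le\rho(k)-1\le\operatorname{diam}k+2\log|k|.$$
In particular, $\{\rho\le r\}$ contains finitely many orbits. Also, $\rho$ varies by at most $1$ on a block.

For forms, set $\rho(b,k)=\rho(k)$ if $k_b>0$, and $\rho(b,k)=\rho(k+\delta_x)$ otherwise. Functions of $\rho$, $\bar x$ and $|k|$ act by multiplying coefficients. Functions of $|k|$ commute with $X$. We fix a smooth cutoff $0\le\eta\le1$, equal to $1$ on $[0,\frac12]$ and to $0$ on $[1,\infty)$.

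**Lemma 3.** For Lipschitz $f$ on $[1,\infty)$, let $f^\sharp(t)=\operatorname{ess\,sup}_{|t'-t|\le1}|f'(t')|$. Let $\psi$ be Lipschitz and $N$-periodic. Then, uniformly in $N$,
$$\|[X,f(\rho)]u\|_N\le C\|f^\sharp(\rho)u\|_N,\qquad \|[X,\psi(\bar x)]u\|_N\le C\operatorname{Lip}(\psi)\|u\|_N.$$
The resulting operator bounds $C\operatorname{Lip}(f)$ and $C\operatorname{Lip}(\psi)$ also hold for the commutators with $X^*$, and in norms weighted by $\rho$.

*Proof.* Put $\Sigma_z=\sum_je^{|z-x_j|}$ and $\Sigma=\sum_zk_z\Sigma_z=e^{\rho-1}$. Moving one particle across $b$ changes $\rho$ by at most $C\min(\Sigma_x,\Sigma_y)/\Sigma$, and changes $\bar x$ by $1/|k|$. Moreover,
$$\sum_bk_b\min(\Sigma_x,\Sigma_y)/\Sigma\le2d,\qquad \sum_bk_b/|k|=2d.$$
The entries of $X_b$ have modulus at most $k_b$, with at most two nonzero entries in each row and column. This proves both inequalities, even after replacing the entries of the commutators by their moduli. The last assertion follows, since these entries connect only values of $\rho$ that differ by at most $1$. ∎

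**Lemma 4.** Fix $0<s<1/2$. If $m_1$ is large and $\mu=(m_1+|k|)^s$, then $\tilde{\mathbf a}=\mu\mathbf a\mu^{-1}$ is bounded on stationary forms, and
$$\langle\omega,\tilde{\mathbf a}\omega\rangle\ge\tfrac{a_-}2\|\omega\|^2,\qquad \|1_{j\le\rho<j+1}\,\tilde{\mathbf a}\,1_{l\le\rho<l+1}\|\le Ce^{-c|j-l|}.$$

*Proof.* Fix $b$, put $a=a_b$, and let $V\supset b$ be a finite set containing the variables of $a$. Multiplication by $a$ does not change $k$ outside $V$, so we freeze those entries. Let $n=\sum_{z\in V}k_z$. This is the Gaussian number operator on $\mathbb R^V$, with quadratic form $E|\nabla f|^2$. We have $\mu=(m+n)^s$ for some $m\ge m_1$.

For $R_t=(t+m+n)^{-1}$, the identity
$$E[\nabla(af)\cdot\nabla g-\nabla f\cdot\nabla(ag)]=E[\nabla a\cdot(f\nabla g-g\nabla f)]$$
gives $\|[a,R_t]\|\le C(t+m)^{-3/2}$. Since $\mu=c_s\int_0^\infty t^{s-1}(1-tR_t)\,dt$, we get $\|[a,\mu]\|\le Cm^{s-1/2}$. Therefore $\|\tilde{\mathbf a}-\mathbf a\|\le Cm_1^{-1/2}$, which proves boundedness and coercivity.

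Let $\Pi_j$ project onto $2^j\le1+n<2^{j+1}$. Multiplication by $a$ is symmetric and bounded on the Gaussian space $H^1$, so $\|\Pi_ja\Pi_l\|\le C2^{-|j-l|/2}$. Uniformly in the frozen entries,
$$e^{\rho(b,k)}\asymp c_0+c_1(1+n)+(1+n)^2,\tag{2.3}$$
where $c_0,c_1\ge0$ depend only on those entries. Hence $w=\mu e^{\pm c\rho}$ is comparable on the range of $\Pi_j$ to a number $w_j$, with $w_j/w_l\le C2^{(s+2c)|j-l|}$. If $s+2c<1/2$, Schur's test shows that $waw^{-1}$ is bounded. This gives the exponential estimate. ∎

By Schur's test again, $\tilde{\mathbf a}$ is bounded in norms weighted by powers of $\rho$, and
$$\|[\tilde{\mathbf a},f(\rho)]\|\le C\operatorname{Lip}(f),\qquad \|1_{\rho>2t}\,\tilde{\mathbf a}\,1_{\rho\le t}\|\le Ce^{-ct}.\tag{2.4}$$

### 2.3 Odd and even sectors

Call $k$ *odd* if some $k_z$ is odd. Then $k_b$ is odd for some $b$. On that block, $X_b$ is invertible with inverse of norm at most $1$. Consequently
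$$\|u_{\rm odd}\|_N\le\|Xu\|_N,\qquad \|1_{\rho>r+1}u_{\rm odd}\|_N\le\|1_{\rho>r}Xu\|_N.\tag{2.5}$$

*Sector $n$* consists of the configurations $k=2(\delta_{z_1}+\dots+\delta_{z_n})$. Put $q_j=\binom{2j}j4^{-j}$ and $q(k)=\prod_zq_{k_z/2}$. Define the symmetric function
$$u_n(z_1,\dots,z_n)=u(k)/\sqrt{q(k)}.$$
For $z=(z_2,\dots,z_n)$, write $[z]=2\sum_{l\ge2}\delta_{z_l}$. Since $q_{j+1}=q_j\frac{2j+1}{2j+2}$, formula (2.1) gives
$$(X_bu)([z]+\delta_x+\delta_y)=\sqrt{([z]_x+1)([z]_y+1)\,q([z])}\ \big(u_n(y,z)-u_n(x,z)\big).\tag{2.6}$$
These are all the coefficients of $Xu$ that involve sector $n$. Thus forms split orthogonally in the same way as series. In sector $n$, the operator $X$ is the discrete gradient of $u_n$, up to weights bounded above and below in terms of $n$. Subtracting a constant from $u_n$ does not change $Xu$.

If $u$ is stationary and $n\ge2$, then $u_n$ lives on a lattice in
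$$V_n=(\mathbb R^d)^n/\{\text{common translations}\},\qquad D:=\dim V_n=(n-1)d.$$
We use the coordinates $z_1=0$, $z=(z_2,\dots,z_n)$. The diameter is a norm on $V_n$, and $\rho=\operatorname{diam}+O_n(1)$ in sector $n$. The usual discrete Poincaré and Rellich theorems therefore apply to $u_n$ on annuli. When $D=1$ an annulus has two components, but $u_2$ is then an even function, so these theorems still apply.

**Lemma 5.** Let $\omega$ be stationary with $\|\omega\|<\infty$. Suppose it is a coefficientwise limit of forms $Xv^j$, where the series $v^j$ need not be periodic. Then $\omega\in\pi_{\operatorname{sl}(\omega)}+\mathcal X$.

*Proof.* Each equation $(X_bv)(k)=\omega_b(k)$ has finitely many unknowns. Every finite linear relation among the left sides is satisfied by the right sides. By linear algebra, $\omega=Xv$ for some series $v$. As $\mathcal X$ is closed, we may treat each degree separately, and its odd and even parts separately.

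The odd part of $v$ is determined by $\omega$, so it is stationary. It has finite norm by (2.5). Since $X$ is bounded in fixed degree, truncation shows that its image is in $\mathcal X$. Sector $1$ contributes $\pi_{\operatorname{sl}(\omega)}$.

For $n\ge2$, the function $v_n(z_1+e_i,\dots,z_n+e_i)-v_n(z_1,\dots,z_n)$ has zero gradient, so it is constant. It is a sum of $n$ discrete derivatives, hence square summable on the infinite lattice in $V_n$. It therefore vanishes, and $v_n$ is stationary. Now subtract its mean on $\{r/4\le\rho\le2r\}$ and multiply by $\eta(\rho/r)$. By Poincaré's inequality on annuli, the gradients of these finite series converge to the gradient of $v_n$ as $r\to\infty$. ∎

### 2.4 A Hardy inequality in high degree

**Lemma 6.** For every $\varepsilon>0$ there is $m_0$ with the following property. Let $N,r\ge1$, $0\le\alpha\le d+1$ and $w=\min(\rho/r,1)^\alpha$. Every finite $N$-periodic series supported in $\{|k|>m_0\}$ satisfies
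$$\|wu/\rho\|_N\le\varepsilon\|wXu\|_N.\tag{2.7}$$

*Proof.* We omit the subscript $N$. In Steps 1 and 2 we assume that $u$ is supported in $\{\rho\le R\}$, and we fix $n_0\ge2$.

*Step 1: many occupied sites.* For a finite set $B$, put $f(B)=(\sum_{\operatorname{supp}k=B}u(k)^2)^{1/2}$. Let $B^b$ be the set obtained by exchanging the endpoints of $b$. The rotation $e^{\pi X_b/2}$ exchanges $k_x$ and $k_y$, up to a sign. Summing over orbits, we get
$$\sum_{(b,B)}(f(B^b)-f(B))^2\le\tfrac{\pi^2}4\|Xu\|^2.$$

Suppose $|B|=n\ge n_0$ and $f(B)\neq0$. Let $W(B)=\sum_{z\in B}(z^1-\bar z^1)^2$, where $\bar z^1$ is the mean first coordinate. A move $z\to z\pm e_1$ to an empty site changes $W$ by $\pm2(z^1-\bar z^1)+1-1/n$. There are at most $2n$ such moves, and each change has modulus at most $2R$. The two moves at the ends of a maximal run of length $l$ in direction $e_1$ contribute $2l-2/n\ge l$ in total. So the changes sum to at least $n$.

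Take $g=e^{-W/(16R^2)}$. Since $1-e^{-t}\ge t-t^2$ for $|t|\le1$,
$$\sum_b\big(1-g(B^b)/g(B)\big)\ge\frac n{32R^2}.$$
Sum the elementary inequality
$$(f(B')-f(B))^2\ge f(B)^2\Big(1-\frac{g(B')}{g(B)}\Big)+f(B')^2\Big(1-\frac{g(B)}{g(B')}\Big)$$
over orbits of $(b,B)$, with $B'=B^b$ and $|B|\ge n_0$. This gives
$$\|1_{|\operatorname{supp}k|\ge n_0}u\|^2\le CR^2n_0^{-1}\|Xu\|^2.$$

*Step 2: few occupied sites.* On a block with $k_b=2l$, the kernel of $X_b$ is spanned by the unit vector with entries $\sqrt{q_jq_{l-j}}$ at $(k_x,k_y)=(2j,2l-2j)$. For odd $k_b$ the kernel is trivial. Since $q_l\to0$, we can choose $0=M_0<M_1<\dots<M_{n_0}$ so that, whenever $k_b>M_{j+1}$, the kernel vector has squared mass at most $1/(8dn_0)$ on $\{\min(k_x,k_y)\le M_j\}$.

Let $P_b$ be the indicator that $|\operatorname{supp}k|<n_0$ and that, for some $j<n_0$, both $k_b>M_{j+1}$ and $\min(k_x,k_y)\le M_j$. On a given block only the largest admissible $j$ matters. Splitting $u$ into its kernel component and the rest, we get on each block
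$$\|P_bu\|^2\le2\|X_bu\|^2+\frac1{4dn_0}\|u\|^2 .$$
A configuration lies in at most $2dn_0$ blocks on which $P_b$ is not identically zero.

Take $m_0\ge n_0M_{n_0}$. If $|k|>m_0$ and $|\operatorname{supp}k|<n_0$, then $k_z>M_{n_0}$ for some $z$. The inequality $k_{z+le_1}>M_{n_0-l}$ cannot hold for all $0\le l\le n_0$. Its first failure gives a bond with $P_b(k)=1$. Hence
$$\|1_{|\operatorname{supp}k|<n_0}u\|^2\le2\|Xu\|^2+\tfrac12\|u\|^2.$$

*Step 3: localization.* We have shown that $\|u\|^2\le(4+CR^2/n_0)\|Xu\|^2$. Also $R\ge2\log m_0$ unless $u=0$. Choosing first $n_0$ and then $m_0$ large, we get $\|u\|\le\varepsilon'R\|Xu\|$, with $\varepsilon'$ as small as we wish.

For general $u$, use a smooth dyadic partition $\sum_j\eta_j(\rho)^2=1$. Lemma 3 gives
$$\|u/\rho\|^2\le C\varepsilon'^2\sum_j\|X(\eta_ju)\|^2\le C\varepsilon'^2\big(\|Xu\|^2+\|u/\rho\|^2\big).$$
Absorbing the last term proves the case $w=1$. Apply that case to $wu$, use $w^\sharp\le Cw/\rho$, and absorb once more. ∎

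We write $m_*\ge2$ for a value of $m_0$ that works for $\varepsilon=1$.

## 3. Decay of the corrector

**Proposition 7.** Let $0<s<1/2$ and $1<\gamma<1+d/2$, and let $\mu$ be as in Lemma 4. For each $\theta$, we have $\xi_\theta=\pi_\theta+Xu$ for a stationary series $u$ that vanishes in sector $1$, and
$$\|\rho^\gamma\mu\,\xi_\theta\|+\|\rho^\gamma\mu\,\mathbf a\xi_\theta\|+\|\rho^{\gamma-1}\mu\,u\|<\infty.$$

*Proof.* Write $\xi=\xi_\theta$ and $J=\mathbf a\xi$.

**Step 0: the potential.** By Lemma 4 and Lax–Milgram, there is $\omega\in\mathcal X$ with $\tilde{\mathbf a}(\mu\pi_\theta+\omega)\perp\mathcal X$. Since $\mu$ commutes with $X$, uniqueness gives $\xi=\pi_\theta+\mu^{-1}\omega$. In particular,
$$\mu J=\tilde{\mathbf a}\mu\xi\perp\mathcal X.\tag{3.1}$$

Approximate $\omega$ by gradients of finite stationary series. Their parts of degree above $m_*$ converge by (2.7), and their odd parts converge by (2.5). The remaining sectors converge pointwise after subtracting constants. Thus $\omega=X(\mu u)$ for a stationary $u$, which we take to vanish in sector $1$. For $m_0\ge m_*$, inequality (2.7) passes to the part of $\mu u$ of degree above $m_0$.

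Put $\mathcal T(r)=\|1_{\rho>r}\omega\|$. The main task is to show that
$$\sup_rr^\gamma\mathcal T(r)<\infty.\tag{3.2}$$
Suppose not. Choose near-maximizers of $r^\gamma\mathcal T(r)$ on longer and longer intervals $(0,R]$. This gives a sequence $r\to\infty$ along which, with $\mathcal T=\mathcal T(r)$,
$$r^\gamma\mathcal T\to\infty,\qquad \mathcal T(tr)\le2\max(1,t^{-\gamma})\,\mathcal T\quad\text{for all }t>0.\tag{3.3}$$
By (2.4), for each fixed $t>0$ and large $r$,
$$\|1_{\rho>tr}\mu J\|\le C_t\mathcal T.\tag{3.4}$$
We pass to subsequences without further mention.

**Step 1: a limit in each sector.** Fix $n\ge2$. Let $u_n^r$ be $u_n$ minus its mean on $\{r/8\le\rho\le r\}$, and put
$$U^r(z)=r^{D/2-1}\mathcal T^{-1}u_n^r(0,\lfloor rz\rfloor).$$
By (2.6), (3.3) and the Poincaré and Rellich theorems, $U^r\to U$ in $L^2_{\rm loc}(V_n\setminus\{0\})$, and the difference quotients converge weakly. The limit is permutation symmetric, and
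$$\|\nabla U\|_{L^2(|z|>t)}\le C_n\max(1,t^{-\gamma}).\tag{3.5}$$

**Step 2: the limiting equation.** Let $\nabla_l$ be the gradient in the position of particle $l$, and let $c_n=2^{-(n-1)/2}$. By (3.4), the rescaled fluxes
$$I_i^r(z)=r^{D/2}\mathcal T^{-1}J_{(0,e_i)}\big(\delta_0+\delta_{e_i}+[\lfloor rz\rfloor]\big)$$
are bounded in $L^2_{\rm loc}(V_n\setminus\{0\})$. We claim that
$$I^r\rightharpoonup c_n\,\bar a\nabla_1U.\tag{3.6}$$

Let $\psi$ be smooth, with compact support in the set where $0,z_2,\dots,z_n$ are distinct. For a form $f$, define
$$f_b^\psi(k)=r^{-D/2}\mathcal T^{-1}\sum_z\psi(z/r)\,f_b(k+[z])$$
if $\operatorname{supp}k\subset[-\sqrt r,\sqrt r]^d$, and $f_b^\psi(k)=0$ otherwise. Define $u^\psi$ by the same formula.

For each fixed $b$, Cauchy–Schwarz and (3.3) bound $\xi_b^\psi$ in $L^2(\nu)$ by $C\|\psi\|_\infty$, with $C$ depending on the support of $\psi$. Let $\Omega_b$ be weak limits. We record three properties.

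First, translating $(b,k)$ by a fixed vector amounts to translating $\psi$ by $O(1/r)$. So $\Omega$ is stationary, and it has finite norm.

Second, for fixed $(b,k)$ and large $r$, the particles of $[z]$ are far from $b$ and $k$. Hence $\xi_b^\psi(k)=(X_bu^\psi)(k)$ and $J_b^\psi=a_b\xi_b^\psi$. By Lemma 5, $\Omega\in\pi_{\operatorname{sl}(\Omega)}+\mathcal X$.

Third, fix $k\ne0$ and sum the identity $(X^*J)(k+[z])=0$ against $r^{-D/2}\mathcal T^{-1}\psi(z/r)$. The bonds touching $k$ contribute $(X^*J^\psi)(k)$. By (2.1), the two bonds of direction $i$ at $z_l$ contribute a discrete derivative in $z_l$ of
$$\sqrt2\,J_{(z_l,z_l+e_i)}\big(k+[z]-\delta_{z_l}+\delta_{z_l+e_i}\big).$$
Since $k\ne0$ is fixed, each translation orbit occurs here for a bounded number of $z$. By (3.4), this function has $\ell^2$ norm $O(\mathcal T)$ on the relevant range of $z$. Summation by parts shows that these bonds contribute $O(1/r)$. Therefore $X^*\mathbf a\Omega=0$.

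By uniqueness, $\Omega=\xi_{\operatorname{sl}(\Omega)}$. From (2.2) and (2.6),
$$\lim\int\psi I^r=\operatorname{sl}(\mathbf a\Omega)=\bar a\operatorname{sl}(\Omega)=c_n\int\psi\,\bar a\nabla_1U.$$
The set where two positions coincide has measure zero, so (3.6) follows.

Now let $\varphi\in C_c^\infty(V_n)$ be symmetric and constant near $0$. Test $X^*J=0$ against the finite stationary series $v$ in sector $n$ with $v_n=\varphi(\cdot/r)$. The weights in (2.6), and the multiplicities from ordering $z$, are bounded and are constant outside a set of vanishing density. So (3.6) gives $\int\nabla_1\varphi\cdot\bar a\nabla_1U=0$. By symmetry,
$$\int_{V_n}\sum_{l=1}^n\nabla_l\varphi\cdot\bar a\nabla_lU=0.\tag{3.7}$$
Averaging over permutations extends (3.7) to nonsymmetric $\varphi$ that are constant near $0$.

**Step 3: the limit vanishes.** The quadratic form in (3.7) defines a Euclidean structure on $V_n$. In it, permutations are isometries and $U$ is harmonic away from $0$.

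If $D=1$, then $U$ is even and affine on each half-line, so it is constant by (3.5). If $D\ge2$, expand $U$ in spherical harmonics.

- The terms growing like $|z|^j$, $j\ge1$, vanish because $\nabla U$ is square integrable at infinity.
- The multiple of the fundamental solution vanishes by (3.7), applied with a radial $\varphi$ equal to $1$ near $0$.
- The dipole term has the form $\lambda(z)|z|^{-D}$, with $\lambda$ linear and permutation invariant. Such a function is $\lambda(z)=v\cdot\sum_lz_l$. Invariance under common translations forces $v=0$.
- A nonzero decaying term of order $j\ge2$ has gradient norm $ct^{1-D/2-j}$ on $\{|z|>t\}$. Since $D/2+j-1\ge d/2+1>\gamma$, this contradicts (3.5) as $t\to0$, by orthogonality.

Thus $U$ is constant. By the normalization of its mean, $U=0$.

**Step 4: the contradiction.** Fix $\varepsilon>0$ and take $m_0\ge m_*$ from Lemma 6. Let $u^r$ be $u$ with the means subtracted as in Step 1 in the finitely many sectors $2\le n\le m_0/2$. Put
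$$\mathcal B=r^{-1}\|1_{r/8\le\rho\le r}\,\mu u^r\|.$$
These sectors contribute $o(\mathcal T)$ to $\mathcal B$, by Steps 1–3. The odd part contributes $O(\mathcal T/r)$, by (2.5). For degrees above $m_0$, use (2.7) with $\alpha=d+1>\gamma$, noting that $\|w\omega\|\le C\mathcal T$ by (3.3). Altogether,
$$\mathcal B\le C\varepsilon\mathcal T+o(\mathcal T),$$
where $C$ does not depend on $\varepsilon$.

Let $\chi=\chi(\rho)$ be $0$ for $\rho\le r/4$, be $1$ for $\rho\ge r/2$, and be linear in between. The series $(1-\chi^2)\mu u^r$ is finite. Hence
$$\chi^2\omega+[X,\chi^2]\mu u^r=\omega-X\big((1-\chi^2)\mu u^r\big)\in\mathcal X.$$
The commutator term is supported in $\{\rho>r/5\}$ and has norm at most $C\mathcal B$. By (3.1) and (3.4),
$$|\langle\chi\tilde{\mathbf a}\mu\xi,\chi\omega\rangle|\le C\mathcal B\mathcal T.$$
For large $r$ we have $\chi\mu\xi=\chi\omega$ and $\mathcal T\le\|\chi\omega\|\le C\mathcal T$. Splitting $\mu\xi$ at $\rho=r/8$ and using (2.4) gives
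$$\|[\chi,\tilde{\mathbf a}]\mu\xi\|\le C\mathcal T/r+Ce^{-cr}=o(\mathcal T).$$
Coercivity now yields $\frac{a_-}2\mathcal T^2\le C\varepsilon\mathcal T^2+o(\mathcal T^2)$. This is impossible for small $\varepsilon$, and (3.2) is proved.

**Step 5: weighted norms.** Apply (3.2) with some $\gamma'\in(\gamma,1+d/2)$. It gives $\|\rho^\gamma\mu\xi\|<\infty$. Lemma 4 then gives $\|\rho^\gamma\mu J\|<\infty$.

For the part of $u$ of degree above $m_*$, take $\alpha=\gamma$ in (2.7), multiply by $r^\gamma$, and let $r\to\infty$. For the odd part, use (2.5). In each remaining sector $n\ge2$, Poincaré's inequality shows that the means of $u_n$ on consecutive annuli $\{2^j\le\rho\le2^{j+1}\}$ differ by at most $C2^{j(1-D/2-\gamma')}$. These means converge. After subtracting their limit, the norm of $u_n$ on the $j$th annulus is at most $C2^{j(1-\gamma')}$. This proves the bound on $u$. ∎

**Proof of Theorem 2.** By linearity, the bounds of Proposition 7 are uniform for $|\theta|\le1$. The finite series $\eta(\rho/\ell)u$ equals $\sum_z\tau_zF$ for a polynomial $F$ with variables in $[-\ell,\ell]^d$. Put $\zeta=X((1-\eta(\rho/\ell))u)\in\mathcal X$. By orthogonality and Lemma 3,
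$$Q_\theta(F)-\theta\cdot\bar a\theta=\langle\zeta,\mathbf a\zeta\rangle\le C\ell^{-2\gamma}.$$
Take $\gamma$ close to $1+d/2$. ∎

## 4. Estimates on the torus

We may assume that $N$ is large. Put $\epsilon_N=N^{-\beta}$, so that $\epsilon_N\ge\max(N^{-1},N^{-d/2})$.

In every dimension, $2\beta<1+d/2$. We can therefore choose $s<1/2$, $\gamma<1+d/2$ and $\alpha>d/2$ so close to these bounds that, with $M=\epsilon_N^{-1/s}$,
$$M^{1-s}\le N^{1+\alpha-\gamma}M^{1-s}\le N^{1+d/2}\epsilon_N,\qquad \alpha\le\gamma,\qquad d(\tfrac12-s)\le\gamma-1.\tag{4.1}$$
If $d\ge3$ we also take $\gamma\ge2$. Let $u^i$, $\xi^i$ and $J^i=\mathbf a\xi^i$ be given by Proposition 7 for $\theta=e_i$.

Reduction modulo $N$ identifies $N$-periodic series and forms supported in $\{\rho\le N/4\}$ with polynomials, or families of polynomials, on the torus. The identification is isometric, so we also write $\|\cdot\|_N$ for the $L^2(\nu)$ norm on the torus, summed over bonds for forms. It respects the local operations below, because we apply them only within $\{\rho\le N/5\}$. A stationary object has $\|\cdot\|_N=N^{d/2}\|\cdot\|$.

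Write $\langle\cdot,\cdot\rangle$ for the *bilinear* $L^2(\nu)$ pairing on the torus, and set
$$\|v\|_{1,N}^2=\|v\|_N^2+N^2\|Xv\|_N^2 .$$
This norm is finite exactly on the domain of $\mathcal E$.

**Lemma 8.** Let $R$ be an $N$-periodic series supported in $\{\rho\le N/10\}$ and vanishing in sector $1$. Then
$$|\langle R,v\rangle|\le C\epsilon_N\|\rho R\|_N\|v\|_{1,N}.$$
If $R$ is supported in degrees above $m_*$, one may replace $\epsilon_N$ by $N^{-1}$.

*Proof.* Lift the coefficients of $v$ with $\rho\le N/4$, and put $v'=\eta(5\rho/N)v$. Then $\langle R,v\rangle=\langle R,v'\rangle$, and $\|Xv'\|_N\le CN^{-1}\|v\|_{1,N}$ by Lemma 3. The odd and high-degree parts of $v'/\rho$ have norm at most $\|Xv'\|_N$, by (2.5) and (2.7).

For $f$ on $\mathbb Z^d$ supported in $\{|z|\le N\}$, we have
$$\sum_z(1+|z|)^{-2}|f(z)|^2\le C(N\epsilon_N)^2\sum_z|\nabla f(z)|^2.$$
For $d\ge3$ this is the discrete Hardy inequality. For $d=1$ it follows from $\sup|f|^2\le CN\sum|\nabla f|^2$. For $d=2$ it follows from $\sup|f|^2\le C\log N\sum|\nabla f|^2$. Apply it in the variable $z_2-z_1$ in each sector $2\le n\le m_*/2$, and conclude by Cauchy–Schwarz. ∎

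Write $Y(\phi)=N^{-d/2}\sum_z\phi(z/N)(p_z^2-1)$. With the cutoff $\kappa=\eta(20\rho/N)1_{|k|\le M}$, define
$$\Phi(\phi)=2N^{-1-d/2}\sum_i\partial_i\phi(\bar x/N)\,\kappa u^i,\qquad \mathcal J_b=N^{-d/2}\sum_i\partial_i\phi(x/N)\,(\kappa J^i)_b,$$
$$\Gamma=\sum_b\mathcal J_b\,NX_bY(\phi),\qquad G=\Big(N^{-d}\sum_bp_x^2p_y^2\Big)^{1/2}.$$

**Lemma 9.** Let $K=1+\|\phi\|_{C^3}$ and $\Phi=\Phi(\phi)$. Then:

1. $\|\frac N2\mathbf aX(Y(\phi)+\Phi)-\mathcal J\|_N\le CK\epsilon_N$.
2. $|\langle\mathcal J,NXv\rangle+\langle Y(A\phi),v\rangle|\le CK\epsilon_N\|v\|_{1,N}$.
3. $|\langle\Gamma-2\int\nabla\phi\cdot\bar a\nabla\phi,\,v\rangle|\le CK^2\epsilon_N\|v\|_{1,N}$.
4. $\|\Phi\|_N\le C\|\nabla\phi\|_\infty/N$, $\ \|G\Phi\|_N\le CK\epsilon_N$, and $\|Y(\psi)\Phi\|_N\le CK\epsilon_N\|\psi\|_\infty$ for bounded $\psi$.

*Proof.* (1) We have $X_bY(\phi)=2(\phi(y/N)-\phi(x/N))p_xp_y$. Commute $X$ with the multipliers in $\Phi$ using Lemma 3, and use $|\bar x-x|\le\rho$ when $k_b>0$. Since $\|u^i\|$ and $\|\rho\xi^i\|$ are finite,
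$$\tfrac N2X_b(Y(\phi)+\Phi)=N^{-d/2}\sum_i\partial_i\phi(x/N)(\kappa\xi^i)_b$$
up to a form of norm $CK/N$. Moreover,
$$\|\mathbf a\kappa\xi^i-\kappa J^i\|\le a_+\|(1-\kappa)\xi^i\|+\|(1-\kappa)J^i\|\le C(N^{-\gamma}+M^{-s})\le C\epsilon_N.$$

(2) Write $J^i=\pi_{\bar ae_i}+g^i$. Then $X^*g^i=0$, and $\operatorname{sl}(g^i)=0$ by (2.2). Since $X_b(p_xp_y)=p_x^2-p_y^2$, summation by parts shows that the $\pi$ terms contribute
$$-\langle Y(A\phi),v\rangle+O(K/N)\|v\|_N.$$

In the $g$ terms only coefficients with $k_b>0$ matter. Replacing $\partial_i\phi(x/N)$ by $\partial_i\phi(\bar x/N)$ costs at most $CKN^{-1}\|\rho g^i\|\,\|v\|_{1,N}$. What remains is $\langle R,v\rangle$, where
$$R=N^{1-d/2}\sum_i\big[X^*,\ \partial_i\phi(\bar x/N)\kappa\big]g^i.$$
Lemma 3 gives $\|\rho R\|_N\le CK$. The coefficients of $R$ in sector $1$ involve only the numbers $g_b^i(\delta_x+\delta_y)$, which vanish. Apply Lemma 8.

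(3) Put $f_b^i=p_xp_y(\kappa J^i)_b$. Then
$$\Gamma=2N^{-d}\sum_{b,i}N\big(\phi(y/N)-\phi(x/N)\big)\,\partial_i\phi(x/N)\,f_b^i.$$
By (2.2), $E\Gamma=2\int\nabla\phi\cdot\bar a\nabla\phi+O(K^2/N)$.

Multiplication by $p_xp_y$ has at most four nonzero entries in each row and column, each of size $O(1+k_b)$. It changes the degree by at most $2$, and changes $\rho(b,k)$ by $O(1)$ in view of (2.3). Thus $f^i$ is supported in $\{\rho\le N/10\}$, and
$$\|\rho^\gamma1_{|k|\le m_*}f^i\|\le C,\qquad \|\rho^\gamma f^i\|\le CM^{1-s}.$$
For $z\in\operatorname{supp}k$ we have $\rho(b,k)\ge\max(\rho(k),|x-z|)$. Hence $\sum_b\rho(b,k)^{-2\alpha}\le C$ for all $k\ne0$. By Cauchy–Schwarz in $b$ and (4.1), the function $\Gamma'=\Gamma-E\Gamma$ satisfies
$$\|1_{|k|\le m_*}\Gamma'\|_N\le CK^2N^{-d/2},$$
$$\|\rho1_{|k|>m_*}\Gamma'\|_N\le CK^2N^{-d/2}N^{1+\alpha-\gamma}M^{1-s}\le CK^2N\epsilon_N.$$
Use Cauchy–Schwarz for the first part, and the second assertion of Lemma 8 for the other.

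(4) The first bound is immediate. By (4.1),
$$N^{-d/2}\big\||k|\Phi\big\|_N\le CKN^{-1-d/2}M^{1-s}\le CK\epsilon_N.$$
The description of multiplication by $p_xp_y$ in (3) gives
$$\|G\Phi\|_N\le C\big(\|\Phi\|_N+N^{-d/2}\||k|\Phi\|_N\big),$$
which proves the second bound.

For the third, use
$$(p_z^2-1)h_k=2k_zh_k+\sqrt{(k_z+1)(k_z+2)}\,h_{k+2\delta_z}+\sqrt{k_z(k_z-1)}\,h_{k-2\delta_z}.$$
After summing over $z$, the transitions that preserve the support have row and column sums $O(|k|)$. The other transitions have entries $\sqrt2$. From a given $k$, at most $N^d$ of them add a site and at most $|\operatorname{supp}k|$ remove one. Cauchy–Schwarz gives
$$\|Y(\psi)\Phi\|_N\le C\|\psi\|_\infty\Big(N^{-d/2}\big\||k|\Phi\big\|_N+\big\||\operatorname{supp}k|^{1/2}\Phi\big\|_N\Big).$$
Finally, $|\operatorname{supp}k|\le\min(|k|,\rho^d)$, so $|\operatorname{supp}k|^{1/2}\le\mu\rho^{\gamma-1}$ by (4.1). The last norm is therefore at most $CK/N$. ∎

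## 5. Proof of Theorem 1

### Part (a)

Put $\phi_t=S_t\phi$ and $K=1+\|\phi\|_{C^3}$. Note that $\|\phi_t\|_{C^3}\le\|\phi\|_{C^3}$. Define
$$\Theta_t=e^{\mathrm iY(\phi_t)+\|\phi_t\|_{L^2}^2-\|\phi\|_{L^2}^2},\qquad \Phi_t=\Phi(\phi_t),\qquad \Psi_t=\Theta_t(1+\mathrm i\Phi_t).$$
We often omit the subscript $t$. We have $|\Theta|\le1$ and
$$\partial_t\Theta=\Theta\Big(\mathrm iY(A\phi_t)-2\int\nabla\phi_t\cdot\bar a\nabla\phi_t\Big).$$
Since $\partial_t\Phi=\Phi(A\phi_t)$, Lemma 9(4) gives
$$\|\partial_t\Psi-\partial_t\Theta\|_N\le CK^3\epsilon_N.\tag{5.1}$$

Pointwise, $\sum_b|NX_bY(\phi_t)|^2\le CK^2G^2$. Consequently
$$\|\Theta v\|_{1,N}\le\|v\|_{1,N}+CK\|Gv\|_N.\tag{5.2}$$
By the chain rule,
$$X\Psi=\mathrm i\Theta X(Y(\phi_t)+\Phi)-\Theta\Phi XY(\phi_t).$$
Using Lemma 9(1) and (4), and then the product rule, we get
$$\begin{aligned}\mathcal E(\Psi,v)&=\mathrm i\langle\mathcal J,\Theta NXv\rangle+O(K^2\epsilon_N)\|v\|_{1,N}\\&=\mathrm i\langle\mathcal J,NX(\Theta v)\rangle+\langle\Gamma,\Theta v\rangle+O(K^2\epsilon_N)\|v\|_{1,N}.\end{aligned}$$
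By Lemma 9(2) and (3), the two main terms add up to $-\langle\partial_t\Theta,v\rangle+O(K^2\epsilon_N)\|\Theta v\|_{1,N}$. Together with (5.1) and (5.2), this proves
$$|\langle\partial_t\Psi,v\rangle+\mathcal E(\Psi,v)|\le CK^3\epsilon_N\big(\|v\|_{1,N}+\|Gv\|_N\big).\tag{5.3}$$

Let $P_t$ be the semigroup of the diffusion, and put $Z_t=P_te^{\mathrm iY(\phi)}-\Psi_t$. Since $P_t$ is Markovian, $|Z|\le2+|\Phi|$. Also $EG^2=d$ and $\operatorname{Var}(G^2)\le CN^{-d}$. Hence
$$\|GZ\|_N\le\sqrt d\,\|Z\|_N+2\|G-\sqrt d\|_N+\|G\Phi\|_N\le C\big(\|Z\|_N+K\epsilon_N\big).\tag{5.4}$$
Taking $v=\bar Z$ in (5.3) gives
$$\tfrac12\tfrac d{dt}\|Z\|_N^2+\mathcal E(Z,\bar Z)\le CK^3\epsilon_N\big(\|Z\|_{1,N}+K\epsilon_N\big).$$
We have $\|Z_0\|_N\le CK/N$. Ellipticity, Young's inequality and Gronwall's lemma now yield
$$\sup_{t\le T}\|Z_t\|_N^2+\int_0^T\|Z_t\|_{1,N}^2\,dt\le CK^6\epsilon_N^2.\tag{5.5}$$
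As $P_te^{\mathrm iY(\phi)}-\Theta_t=Z_t+\mathrm i\Theta_t\Phi_t$, this proves (1.2).

### Part (b)

Order the times and apply the Markov property and (1.2), starting from the last time. All remaining factors have modulus at most one, and the process is stationary, so the errors add. The $C^3$ norms of the successive test functions are at most $\sum_j\|\phi_j\|_{C^3}$. The process $\mathcal Y$ satisfies the same recursion without error.

It remains to compare the laws at a single time. The bound $|Ee^{\mathrm i\lambda(p_0^2-1)}-e^{-\lambda^2}|\le C|\lambda|^3$, independence, and a Riemann sum estimate give
$$\big|Ee^{\mathrm iY(\psi)}-e^{-\|\psi\|_{L^2}^2}\big|\le C(1+\|\psi\|_{C^1})^3(N^{-d/2}+N^{-1}).$$
This proves (1.3).

### Part (c)

We use the Lyons–Zheng decomposition [15, §5.7]. It writes $Y_t^N(\phi)-Y_{t'}^N(\phi)$ as half the difference of a forward and a backward martingale increment. Each has quadratic variation equal to the time integral of $\sum_ba_b(NX_bY(\phi))^2$, and this integrand is at most $C\|\nabla\phi\|_\infty^2G^2$.

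For every $q\ge2$, the Burkholder–Davis–Gundy inequality and independence under $\nu$ give, respectively,
$$\|Y_t^N(\phi)-Y_{t'}^N(\phi)\|_{L^q}\le C_q\|\nabla\phi\|_\infty|t-t'|^{1/2},\qquad \|Y_t^N(\phi)\|_{L^q}\le C_q\|\phi\|_\infty.$$
For the Fourier mode of frequency $j$ and $0<\lambda\le1$, the increment is therefore at most $C_q(|j|\,|t-t'|^{1/2})^\lambda$ in $L^q$.

Choose $\lambda$ and $\sigma'$ with $d/2+\lambda<\sigma'<\sigma$. Minkowski's inequality gives
$$\mathbb E\|Y_t^N-Y_{t'}^N\|_{H^{-\sigma'}}^q\le C|t-t'|^{\lambda q/2},\qquad \mathbb E\|Y_0^N\|_{H^{-\sigma'}}^q\le C.$$
Take $q>2/\lambda$. Kolmogorov's criterion and the compact embedding $H^{-\sigma'}\subset H^{-\sigma}$ give tightness. Part (b) identifies the limit.

### Part (d)

We have $\log Ee^{\mathrm i\lambda(p_0^2-1)}=-\lambda^2-\frac{4\mathrm i}3\lambda^3+O(\lambda^4)$. For a trigonometric polynomial $\phi$, it follows that
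$$Ee^{\mathrm iY(\phi)}=e^{-\|\phi\|_{L^2}^2}\Big(1-\tfrac{4\mathrm i}3N^{-d/2}\int\phi^3+O(N^{-d})\Big).$$
Take $\phi(z)=1+\cos2\pi z^1$. Since $\int\phi^3\ne0$, we obtain the lower bound for (1.3). For $t>0$ we also have $\int(S_t\phi)^3\ne\int\phi^3$. The expectation of the difference in (1.2) then has modulus at least $cN^{-d/2}$, and so its $L^2$ norm is at least $cN^{-d/2}$.

Finally, let $d\ge3$ and suppose the model is nongradient. Then $u^j\ne0$ for some $j$. Take $\phi(z)=\cos2\pi z^j$, so that $\phi_t$ is a positive multiple of $\phi$. Keeping a single orbit on which $u^j\ne0$ shows that $\|\Phi_t\|_N\ge c/N$ for all $t\le T$. Since $\gamma\ge2$, we also have $\|\rho\Phi_t\|_N\le C/N$.

By (5.2), (5.4) and (5.5), there is $t\le T$ with $\|\bar\Theta_tZ_t\|_{1,N}\le C/N$. At this time, Lemma 8 gives
$$\big\langle\Phi_t,\ \bar\Theta_t(P_te^{\mathrm iY(\phi)}-\Theta_t)\big\rangle=\mathrm i|\Theta_t|^2\|\Phi_t\|_N^2+O(N^{-3}).$$
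Here $|\Theta_t|$ is deterministic and bounded below. By Cauchy–Schwarz,
$$\|P_te^{\mathrm iY(\phi)}-\Theta_t\|_N\ge c/N .$$
This completes the proof of Theorem 1. ∎

## References

1. F. Hernández, *Equilibrium fluctuations for a nongradient energy conserving stochastic model*, arXiv:1006.5861.
2. S. R. S. Varadhan, *Nonlinear diffusion limit for a system with nearest neighbor interactions II*, Pitman Res. Notes Math. Ser. 283 (1993), 75–128.
3. S. Olla, M. Sasada, *Macroscopic energy diffusion for a chain of anharmonic oscillators*, Probab. Theory Related Fields 157 (2013), 721–775.
4. C. Liverani, S. Olla, M. Sasada, *Diffusive scaling in energy Ginzburg–Landau dynamics*, arXiv:1509.06116.
5. A. Giunti, C. Gu, J.-C. Mourrat, *Quantitative homogenization of interacting particle systems*, arXiv:2011.06366.
6. C. Gu, J.-C. Mourrat, M. Nitzschner, *Quantitative equilibrium fluctuations for interacting particle systems*, arXiv:2401.10080.
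7. T. Funaki, C. Gu, H. Wang, *Quantitative homogenization and hydrodynamic limit of non-gradient exclusion process*, arXiv:2404.12234.
8. C. Gu, L. Yang, *Relaxation to equilibrium of conservative dynamics II: non-gradient exclusion processes*, arXiv:2509.20797.
9. C. Gu, B. Zhou, *Quadratic fluctuations of speed-change Kawasaki dynamics*, arXiv:2607.01629.
10. B. Gess, V. Konarovskyi, *A quantitative central limit theorem for the simple symmetric exclusion process*, arXiv:2408.01238.
11. M. Avellaneda, F.-H. Lin, *Compactness methods in the theory of homogenization*, Comm. Pure Appl. Math. 40 (1987).
12. A. Savu, *Closed and exact functions in the context of Ginzburg–Landau models*, arXiv:math/0506002.
13. C. Landim, S. Olla, S. R. S. Varadhan, *Symmetric simple exclusion process: regularity of the self-diffusion coefficient*, Comm. Math. Phys. 224 (2001).
14. C. Giardinà, J. Kurchan, F. Redig, *Duality and exact correlations for a model of heat conduction*, J. Math. Phys. 48 (2007).
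15. M. Fukushima, Y. Oshima, M. Takeda, *Dirichlet Forms and Symmetric Markov Processes*, 2nd ed., de Gruyter, 2011.
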